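\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\be}{\mathbf{e}}

\title{Sharp uniqueness and non-uniqueness of the Ricci flow initial value problem in the class of bounded metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(M,g_0)$ be a closed Riemannian manifold of dimension $n$. Call a Ricci--DeTurck flow $g(t)$ a bounded solution with initial value $g_0$ if it is smooth for $t>0$, is uniformly equivalent to $g_0$, and tends to $g_0$ in $L^p$ for all $p<\infty$. Let $K(t)=t\|\Rm(g(t))\|_\infty$. We show that a bounded solution with $K\in L^q(dt/t)$ for some $1\leqslant q\leqslant2$ is the classical solution. For $n\geqslant3$ and every $g_0$, we construct infinitely many bounded solutions with $K(t)\to0$ and $K\in L^q(dt/t)$ for all $q>2$. Hence every closed Riemannian manifold of dimension at least three, even a flat torus, is the initial metric measure space of infinitely many non-isometric smooth Ricci flows with curvature $o(1/t)$. Uniqueness comes from a Hardy-type inequality for an eigenvalue. Non-uniqueness comes from adapting the lacunary transfer from high to low frequencies used by Cui \cite{Cui} for the Navier--Stokes equations.
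\end{abstract}

\section{Introduction}

Does a closed Riemannian manifold determine its Ricci flow, if the flow is smooth only for positive times and takes on the initial metric boundedly and in measure? Positive answers are known under smallness conditions or lower curvature bounds. We show that in dimension at least three the answer is in general negative, and we find the exact integrability exponent of the curvature at which it changes.

Let $M$ be a closed connected manifold of dimension $n\geqslant2$. The Ricci flow is the equation
\begin{equation}\label{RF}
\partial_t\hat g=-2\Ric(\hat g).
\end{equation}
Initial values of low regularity are usually prescribed in DeTurck's gauge. Fix a smooth metric $h$ on $M$, with connection $\nabla$, and consider
\begin{equation}\label{RD}
\partial_tg=-2\Ric(g)+\mathcal L_Wg,\qquad W^c=g^{ab}\big(\Gamma(g)^c_{ab}-\Gamma(h)^c_{ab}\big).
\end{equation}
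If $g$ solves \eqref{RD} on $M\times(0,T]$, then a solution of \eqref{RF} is given by
\begin{equation}\label{Phi}
\hat g(t)=\Phi_t^*g(t),\qquad\partial_t\Phi_t=-W\circ\Phi_t,\qquad\Phi_T=\mathrm{id}.
\end{equation}

By the work of Hamilton \cite{H82} and DeTurck \cite{DeT}, a smooth metric is the initial value of exactly one solution that is smooth up to $t=0$. We call it the \emph{classical solution}. The natural scale-invariant space for \eqref{RD} is $L^\infty$. Simon \cite{Sim} solved \eqref{RD} for continuous data. Koch and Lamm \cite{KL} proved well-posedness for small $L^\infty$ perturbations of the Euclidean metric, and Burkhardt-Guim \cite{BG} developed this theory for continuous metrics on closed manifolds. Lamm and Simon \cite{LS} and Chu and Lee \cite{CL} treated bounded metrics with critical Sobolev regularity. All these results rest on the smallness of a scale-invariant norm that controls the oscillation of the metric.

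A related question asks which conditions force a flow to be smooth down to $t=0$ when its distance functions converge to that of a smooth metric. Richard \cite{Ric} showed that a lower curvature bound suffices on surfaces. Deruelle, Schulze and Simon \cite{DSS} showed that $\Ric\geqslant-1$ and $|\Rm|\leqslant C/t$ suffice in any dimension. Lee and Topping \cite{LT} obtained a further result under a lower curvature bound.

In the negative direction, Topping and Yin \cite{TY1} found a non-static Ricci flow whose distances converge to those of the Euclidean plane. Its area measure does not converge to Lebesgue measure, and they proved in \cite{TY2} that on a Riemann surface the initial measure does determine the flow. Angenent and Knopf \cite{AK} proved non-uniqueness from certain singular cones in dimensions $n\geqslant5$. To our knowledge it has remained open whether uniqueness can fail for a smooth initial metric when both distances and volumes converge, and whether smallness can be dropped from the uniqueness theory of \eqref{RD} in $L^\infty$. We use the following terminology.

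\begin{definition}
$(1)$ An \emph{$L^\infty$ metric} is a measurable symmetric $2$-tensor $g_0$ such that $\Lambda^{-1}h\leqslant g_0\leqslant\Lambda h$ on $M$ for some $\Lambda\geqslant1$.

$(2)$ A \emph{bounded solution with initial value $g_0$} is a smooth solution $g$ of \eqref{RD} on $M\times(0,T]$ such that $\Lambda^{-1}h\leqslant g(t)\leqslant\Lambda h$ for some $\Lambda$ independent of $t$, and $g(t)\to g_0$ in $L^1(M)$ as $t\to0$.

$(3)$ For a solution $g$ and a time-dependent tensor $v$ we put
$$
K_g(t)=t\|\Rm(g(t))\|_\infty,\qquad D_v(t)=\sqrt t\,\|\nabla v(t)\|_\infty+t\|\nabla^2v(t)\|_\infty .
$$
\end{definition}

A bounded solution converges to $g_0$ in every $L^p$ with $p<\infty$. The function $K_g$ is invariant under diffeomorphisms, and its norms in $L^q(dt/t)$ are invariant under parabolic scaling. Our first result is a uniqueness theorem with no restriction on $\Lambda$.

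\begin{theorem}\label{T1}
Let $g_0$ be smooth and let $g$ be a bounded solution with initial value $g_0$. Assume one of the following:

$(a)$ $K_g\in L^q((0,T),dt/t)$ for some $1\leqslant q\leqslant2$;

$(b)$ $K_g(t)\to0$ as $t\to0$, and the scalar curvature of $g$ is bounded below.

\noindent Then $g$ is the classical solution.
\end{theorem}

For $q>2$ uniqueness fails for every initial value. In fact, after enlargement by a constant factor, any classical solution on $M$ can be approximated by solutions that start from $g_0$.

\begin{theorem}\label{T2}
Let $n\geqslant3$. Let $g_0$ be an $L^\infty$ metric that is continuous at almost every point, and let $g_1$ be any smooth metric. There is $c_0\geqslant1$, equal to $1$ if $g_1=g_0$, with the following property. Let $c>c_0$ and suppose that the classical solution $\bar g$ with $\bar g(0)=cg_1$ exists on $[0,T]$. Then for all $0<\varepsilon<T$ and $m\in\mathbb N$ there is a bounded solution $g$ on $M\times(0,T]$ with initial value $g_0$ such that:

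$(1)$ $\|g-\bar g\|_{C^m(M\times[\varepsilon,T])}\leqslant\varepsilon$;

$(2)$ $D_g$ and $K_g$ tend to $0$ as $t\to0$, and belong to $L^q((0,T),dt/t)$ for all $2<q\leqslant\infty$;

$(3)$ $g(t)\geqslant(1-o(1))g_0$ uniformly on $M$ as $t\to0$.
\end{theorem}

This is also an existence theorem for metrics with arbitrarily large jumps, and for $L^\infty$ metrics with arbitrary behaviour near a closed null set. For the Ricci flow itself it has the following consequence, in which $d_g$ and $\mu_g$ denote distance and volume measure.

\begin{corollary}\label{C}
Let $n\geqslant3$ and let $g_0$ be smooth. For some $T>0$ there are infinitely many pairwise non-isometric smooth Ricci flows $\hat g$ on $M\times(0,T]$ with $K_{\hat g}(t)\to0$, each of which admits a homeomorphism $\Phi_0$ of $M$ such that, as $t\to0$,
$$
d_{\hat g(t)}(y,y')\to d_{g_0}(\Phi_0y,\Phi_0y')\ \ \mbox{uniformly},\qquad(\Phi_0)_*\mu_{\hat g(t)}\to\mu_{g_0}\ \ \mbox{weakly}.
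$$
\end{corollary}

Thus for $n\geqslant3$ and any smooth $g_0$, the bounded solutions with $K_g\in L^q(dt/t)$ form a uniqueness class if and only if $q\leqslant2$.

The method comes from Cui's study \cite{Cui} of the Navier--Stokes equations in logarithmically refined Besov spaces, which builds on Bourgain and Pavlovi\'c \cite{BP}, Yoneda \cite{Yon} and Wang \cite{Wang}. There, many waves of lacunary frequencies and small normalized amplitudes $a_j$ feed the low frequencies. Their effect is of size $\sum a_j^2$, while the norm sees only $\sum a_j^q$. The matching positive results come from Hardy-type inequalities in $L^q(dt/t)$. We use both ideas, but no theorem of \cite{Cui}. The transfer has a simple form for the Ricci flow: the oscillation in
$$
e^{a\cos Nz_3}dz_1^2+e^{-a\cos Nz_3}dz_2^2+dz_3^2
$$
dies out in time $N^{-2}$ and leaves the coefficient of $dz_3^2$ larger by about $a^2/4$. We superpose infinitely many waves of this kind. Since $\sum a_j=\infty$, the main difficulty is to keep the metric bounded and to make it converge to $g_0$. This is done with a bounded trapping region in the space of metrics, in which $g_0$ is the only point where the construction can stop (Lemma \ref{trap}).

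Infinite inverse cascades were used to prove non-uniqueness for the Navier--Stokes equations by Coiculescu and Palasek \cite{CP} and, from smooth data, by Cheskidov, Dai and Palasek \cite{CDP}. Chen, Liu and Yin \cite{CLY} found the uniqueness threshold $q=2$ in $\dot B^{-1}_{\infty,q}$. Ricci flows on tori that depend on one variable were studied in \cite{CIJ}. Adding localized oscillations inside an open constraint set is the scheme of convex integration \cite{Nash,MS}, although here every iterate is an exact solution. Oscillating tangentially to a barrier is an idea familiar from the games of Kohn and Serfaty \cite{KS}.

Section 2 collects three preliminary lemmas. Theorem \ref{T1} is proved in Section 3. Theorem \ref{T2} and Corollary \ref{C} are proved in Section 4.

\section{Preliminary lemmas}

Curvature is measured with the evolving metric, and other tensors with $h$ unless a subscript says otherwise. We write $\Sc$ for the scalar curvature and $L_g=\partial_t-g^{ab}\nabla_a\nabla_b$. By \cite[Lemma 2.1]{Shi}, equation \eqref{RD} is the same as
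\begin{equation}\label{shi}
L_gg=Q_g(\nabla g)+Z(g).
\end{equation}
Here $Z(g)$ is a contraction of $g$, $g^{-1}$ and the curvature of $h$, and
\begin{align*}
Q_g(\nabla g)_{ij}=\tfrac12g^{ab}g^{pq}\big(&\nabla_ig_{pa}\nabla_jg_{qb}+2\nabla_ag_{jp}\nabla_qg_{ib}-2\nabla_ag_{jp}\nabla_bg_{iq}\\
&-2\nabla_jg_{pa}\nabla_bg_{iq}-2\nabla_ig_{pa}\nabla_bg_{jq}\big).
\end{align*}
We use the standard parabolic $L^p$ and Schauder estimates \cite{LSU}. They imply that a classical solution can be continued as long as it stays uniformly equivalent to $h$ and bounded in $C^2$.

\begin{lemma}\label{stab}
For each $\Lambda\geqslant1$ there are $\delta,C>0$, depending only on $\Lambda$ and $h$, with the following property. Let $g,\tilde g$ be smooth on $M\times[t_0,t_1]$. Assume that $g$ solves \eqref{shi}, that $\Lambda^{-1}h\leqslant\tilde g\leqslant\Lambda h$, and that $v=g-\tilde g$ satisfies $|v|\leqslant\delta$. Put
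$$
E=L_{\tilde g}\tilde g-Q_{\tilde g}(\nabla\tilde g)-Z(\tilde g),\qquad\kappa(t)=1+\|\nabla\tilde g(t)\|_\infty^2+\|\nabla^2\tilde g(t)\|_\infty.
$$
Then for $t_0\leqslant t\leqslant t_1$,
$$
\|v(t)\|_\infty\leqslant\exp\Big(C\int_{t_0}^t\kappa\Big)\Big(\|v(t_0)\|_\infty+\int_{t_0}^t\|E\|_\infty\Big).
$$
\end{lemma}

\begin{proof}
Subtracting the two equations gives
\begin{equation}\label{diff}
L_gv=(g^{ab}-\tilde g^{ab})\nabla_a\nabla_b\tilde g+Q_g(\nabla g)-Q_{\tilde g}(\nabla\tilde g)+Z(g)-Z(\tilde g)-E.
\end{equation}
For small $\delta$ we have $(2\Lambda)^{-1}h\leqslant g\leqslant2\Lambda h$, and hence
$$
L_g|v|^2\leqslant-\Lambda^{-1}|\nabla v|^2+C|v|\big(|\nabla v|^2+\sqrt\kappa\,|\nabla v|+\kappa|v|\big)+2|v||E|.
$$
If $C\delta\leqslant(2\Lambda)^{-1}$, the right side is at most $C'\kappa|v|^2+2|v||E|$. The maximum principle and Gronwall's inequality finish the proof.
\end{proof}

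Let $\lambda(t)$ be the lowest eigenvalue of $-2\Delta_{g(t)}+\Sc(g(t))$, and let $\lambda_-=\max\{-\lambda,0\}$. The second part of the next lemma is the Hardy-type inequality behind Theorem \ref{T1}.

\begin{lemma}\label{hardy}
Let $g$ be a smooth solution of \eqref{RD} on $M\times(0,T]$.

$(1)$ If $K_g\in L^q((0,T),dt/t)$ with $1\leqslant q<\infty$, then $K_g(t)\to0$ as $t\to0$.

$(2)$ $\displaystyle\int_0^T\lambda_-(t)\,dt\leqslant T\lambda_-(T)+C_n\int_0^TK_g(t)^2\,\frac{dt}t$.
\end{lemma}

\begin{proof}
All quantities are geometric, so we work with the Ricci flow $\hat g$.

(1) By the maximum principle, $k(t)=\|\Rm(t)\|_\infty$ satisfies $k'\leqslant C_nk^2$. Thus $k(s)\geqslant k(t)/(1+C_n(t-s)k(t))$ for $s<t$. This gives
$$
K_g(s)\geqslant\frac{K_g(t)}{2+C_nK_g(t)}\qquad\mbox{for }t/2\leqslant s\leqslant t.
$$
Since $\int_{t/2}^tK_g^q\,ds/s\to0$, the claim follows.

(2) The function $\lambda$ is locally Lipschitz. At a time where it is differentiable, its derivative equals that of the Rayleigh quotient of a fixed normalized first eigenfunction $w$. Using $\partial_t\Sc=\Delta\Sc+2|\Ric|^2$ and $\partial_td\mu=-\Sc\,d\mu$, and taking norms in $\hat g$, we get
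$$
\lambda'=\int\Big[4\Ric(dw,dw)+(\Delta\Sc+2|\Ric|^2)w^2-\Sc\big(2|dw|^2+(\Sc-\lambda)w^2\big)\Big]d\mu.
$$
The eigenvalue equation gives $\Delta(w^2)=2|dw|^2+(\Sc-\lambda)w^2$. Integration by parts therefore leaves
$$
\lambda'=\int\big[4\Ric(dw,dw)+2|\Ric|^2w^2\big]d\mu,
$$
a formula due to Cao \cite{Cao}. Also $2\int|dw|^2=\lambda-\int\Sc\,w^2\leqslant2\|\Sc\|_\infty$. Hence $\lambda'\leqslant C_nk^2$, and
$$
\lambda_-(s)\leqslant\lambda_-(T)+C_n\int_s^Tk(t)^2dt.
$$
Integrate in $s$ and exchange the order of integration.
\end{proof}

We next compute the effect of a plane wave. Take $h$ Euclidean on $\R^n$, fix $k\in\{1,\dots,n\}$, and let $g=\sum_ie^{X_i(s,\theta)}dz_i^2$, where $s$ is time and $\theta=z_k$. Write $'$ for $\partial_\theta$. Then $Q_g(\nabla g)$ is diagonal, with entries $-e^{X_i-X_k}(X_i')^2$ for $i\neq k$ and $\frac12|X'|^2-2(X_k')^2$ for $i=k$. So \eqref{shi} becomes
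\begin{equation}\label{cell}
\begin{aligned}
\partial_sX_i&=e^{-X_k}X_i''\qquad(i\neq k),\\
\partial_sX_k&=e^{-X_k}\big(X_k''-(X_k')^2+\tfrac12|X'|^2\big).
\end{aligned}
\end{equation}
We take $\theta\in\R/2\pi\mathbb Z$ and write $\langle\cdot\rangle$ for the mean in $\theta$. The standard basis of $\R^n$ is $e_1,\dots,e_n$.

\begin{lemma}\label{wave}
There is $a_0=a_0(n)>0$ such that, for each $k$ and each $p\in\R^n$ with $|p|\leqslant a_0$, the system \eqref{cell} has a solution $X^k(s,\theta;p)$ on $s\geqslant0$ with the following properties.

$(1)$ $X^k(\cdot,\cdot\,;0)=0$. The function $X^k$ and its derivatives in $(s,\theta,p)$ of order at most $4$ are bounded by $C_ne^{-s/2}$.

$(2)$ $X^k(0,\theta;p)=p\cos\theta+\beta^k(p)$, where $\beta^k$ is smooth and
\begin{equation}\label{drift}
\beta^k(p)=b^k(p)+O(|p|^3),\qquad b^k(p)=-\tfrac14p_k\,p-\tfrac18\big(|p|^2-2p_k^2\big)e_k.
\end{equation}
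\end{lemma}

\begin{proof}
Let $\mathcal E^m$ be the space of $X$ for which $e^{s/2}X$ belongs to the parabolic H\"older space of order $m+\frac12$ on $[0,\infty)\times\R/2\pi\mathbb Z$. Consider the linear map
$$
X\mapsto\big(\partial_sX-X'',\ X(0)-\langle X(0)\rangle\big).
$$
It is an isomorphism from $\mathcal E^8$ onto the product of $\mathcal E^6$ and the mean-zero functions in $C^{8,1/2}$. Indeed, for a source $f$ the mean is recovered as $\langle X\rangle(s)=-\int_s^\infty\langle f\rangle$. The mean-zero part is found by solving forward, where the heat semigroup decays like $e^{-s}$, and the Schauder estimates give the bound in $\mathcal E^8$.

The system \eqref{cell} reads $\partial_sX-X''=\mathcal N(X)$, where $\mathcal N:\mathcal E^8\to\mathcal E^6$ is smooth and vanishes to second order at $0$. The inverse function theorem gives a smooth map $p\mapsto X\in\mathcal E^8$ that solves \eqref{cell} and satisfies
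$$
X(0)-\langle X(0)\rangle=p\cos\theta,\qquad X=e^{-s}p\cos\theta+O(|p|^2)\ \mbox{ in }\mathcal E^8.
$$
This proves (1). By parabolic regularity $X$ is smooth in all variables. Averaging \eqref{cell} gives
$$
\partial_s\langle X_i\rangle=\langle e^{-X_k}X_k'X_i'\rangle\quad(i\neq k),\qquad\partial_s\langle X_k\rangle=\tfrac12\langle e^{-X_k}|X'|^2\rangle.
$$
Integrate over $s>0$ and use $\int_0^\infty e^{-2s}\langle\sin^2\theta\rangle ds=\frac14$. Up to $O(|p|^3)$, the vector $\beta^k(p)=\langle X(0)\rangle$ has components $-\frac14p_kp_i$ for $i\neq k$ and $-\frac18|p|^2$ for $i=k$. This is \eqref{drift}.
\end{proof}

\section{The proof of Theorem \ref{T1}}

Let $g$ satisfy the hypotheses of Theorem \ref{T1}. We first obtain an upper bound for $g^{-1}$ and an upper bound for the volume. A blow-up argument then shows that $g(t)\to g_0$ uniformly.

Under either hypothesis,
\begin{equation}\label{J}
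K_g(t)\to0\quad\mbox{and}\quad J(t):=\int_0^t\lambda_-(s)\,ds\to0\qquad\mbox{as }t\to0.
\end{equation}
In case $(a)$, Lemma \ref{hardy}(1) shows that $K_g$ is bounded and so lies in $L^2(dt/t)$, and then Lemma \ref{hardy}(2) applies. In case $(b)$ we use $\lambda\geqslant\min\Sc$.

Write $L=L_g$. By \eqref{Phi}, $(Lw)\circ\Phi_t=(\partial_t-\Delta_{\hat g})(w\circ\Phi_t)$ for every function $w$. Consequently
\begin{equation}\label{energy}
\begin{aligned}
\frac d{dt}\int w^2d\mu_g&=2\int w\,Lw\,d\mu_g-\int\big(2|dw|_g^2+\Sc\,w^2\big)d\mu_g\\
&\leqslant2\int w\,Lw\,d\mu_g+\lambda_-\int w^2d\mu_g.
\end{aligned}
\end{equation}
Using Nash's embedding theorem, fix a smooth isometric embedding $\iota:(M,g_0)\to\R^d$.

\begin{lemma}\label{onesided}
There is $C>0$ such that, for $0<t\leqslant T$ and $f\in C^\infty(M)$,
\begin{gather}
\mathrm{tr}_{g(t)}g_0\leqslant n+Ct,\label{trace}\\
\|f\|_{L^2(g(t))}\leqslant e^{J(t)/2}\big(\|f\|_{L^2(g_0)}+Ct\|\nabla^2f\|_{L^2(h)}\big).\label{vol}
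\end{gather}
\end{lemma}

\begin{proof}
Since $|Lf|\leqslant C|\nabla^2f|$, the estimate \eqref{vol} follows by integrating \eqref{energy} with $w=f$ over $[t_0,t]$ and letting $t_0\to0$.

Let $u=\mathrm{tr}_gg_0=\sum_\alpha|d\iota^\alpha|_g^2$. Bochner's formula along the Ricci flow gives
$$
Lu=\sum_\alpha\Big(-2|\mathrm{Hess}_g\iota^\alpha|_g^2+2\langle d\iota^\alpha,dL\iota^\alpha\rangle_g\Big).
$$
We have $|dL\iota^\alpha|\leqslant C(1+|\nabla g|)$. Also $\mathrm{Hess}_g\iota^\alpha=\nabla^2\iota^\alpha-d\iota^\alpha(\Gamma(g)-\Gamma(h))$. The forms $d\iota^\alpha$ span each cotangent space, and $|\Gamma(g)-\Gamma(h)|$ is comparable to $|\nabla g|$. Therefore
$$
Lu\leqslant-c|\nabla g|^2+C(1+|\nabla g|)\leqslant C_1.
$$
The computation \eqref{energy} is valid for the positive part $w=(u-n-C_1t)_+$, with $Lw$ replaced by $Lu-C_1\leqslant0$. Hence $e^{-J(t)}\int w^2d\mu_g$ is non-increasing. It tends to $0$ as $t\to0$, because $u$ is bounded and $u\to n$ in $L^1$. So $w=0$.
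\end{proof}

\begin{lemma}\label{unif}
$\|g(t)-g_0\|_\infty\to0$ as $t\to0$.
\end{lemma}

\begin{proof}
Let $t_j\to0$ and $y_j\in M$. It suffices to show that $|g(y_j,t_j)-g_0(y_j)|\to0$ along a subsequence. Put $r_j=\sqrt{t_j}$, $z_j=\Phi_{t_j}^{-1}(y_j)$, and
$$
\hat g_j(s)=r_j^{-2}\hat g(t_js),\qquad F_j(\cdot,s)=r_j^{-1}\big(\iota\circ\Phi_{t_js}-\iota(y_j)\big).
$$
By \eqref{J}, the curvature of $\hat g_j(s)$ tends to $0$ uniformly for $s$ in compact subsets of $(0,\infty)$. Since $g$ is uniformly equivalent to $h$, the $\hat g_j(s)$-balls of radius $\varrho\leqslant1/r_j$ have volume at least $c\varrho^n$. We may therefore apply the injectivity radius estimate of \cite{CGT} and Hamilton's compactness theorem \cite{H95}. A subsequence of $(M,\hat g_j(s),z_j)$ converges smoothly, for $s>0$, to a complete flat static flow with Euclidean volume growth. This limit is $\R^n$.

The maps $F_j$ satisfy
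$$
F_j(z_j,1)=0,\qquad C^{-1}|\xi|_{\hat g_j}\leqslant|dF_j(\xi)|\leqslant C|\xi|_{\hat g_j},\qquad|(\partial_s-\Delta_{\hat g_j})F_j|\leqslant Cr_j.
$$
Testing the last relation with a spatial cutoff and using the gradient bound shows that $F_j$ is locally bounded, uniformly in $j$. By interior $L^p$ estimates, along a subsequence $F_j$ and $dF_j$ converge locally uniformly. The limit $F$ solves the heat equation on $\R^n\times(0,\infty)$. We may assume that the submanifolds $r_j^{-1}(\iota(M)-\iota(y_j))$ converge to an $n$-plane $P$, so that $F$ takes values in $P$.

The two-sided bound on $dF$ makes each $F(\cdot,s):\R^n\to P$ a covering map, hence a bi-Lipschitz diffeomorphism, with constant independent of $s$. Since $dF$ is bounded, $|\partial_sF|\leqslant Cs^{-1/2}$. So $F(\cdot,s)$ converges uniformly as $s\to0$ to a bi-Lipschitz homeomorphism $F_0:\R^n\to P$, and $F(\cdot,s)=e^{s\Delta}F_0$. By \eqref{trace} we have $|dF|^2\leqslant n$, and therefore $|dF_0|^2\leqslant n$ almost everywhere.

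Let $\phi\in C_c^\infty(\R^d)$. Apply \eqref{vol} to $f=\phi(r_j^{-1}(\iota-\iota(y_j)))$ at time $t_js$, and divide by $r_j^{n/2}$. By \eqref{J} and Fatou's lemma,
$$
\|\phi\circ F(\cdot,s)\|_{L^2(\R^n)}\leqslant\|\phi\|_{L^2(P)}+C_\phi s.
$$
Letting $s\to0$ and changing variables, we find $|\det dF_0|\geqslant1$ almost everywhere. Together with $|dF_0|^2\leqslant n$, this forces all singular values of $dF_0$ to equal $1$. Thus $F_0$ and $F_0^{-1}$ are both $1$-Lipschitz. So $F_0$ is an affine isometry, and $F(\cdot,1)=F_0$.

The squared singular values of $dF_j(z_j,1)$ are the eigenvalues of $g_0(y_j)$ relative to $g(y_j,t_j)$. We have just shown that they tend to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\tilde g$ be the classical solution with initial value $g_0$. By Lemma \ref{unif}, for some $t_1>0$ we can apply Lemma \ref{stab} with $E=0$ on every interval $[t_0,t_1]$ with $t_0>0$. Letting $t_0\to0$ gives $g=\tilde g$ on $(0,t_1]$. Uniqueness of classical solutions gives the same at later times.
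\end{proof}

\section{The proof of Theorem \ref{T2}}

From now on $n\geqslant3$. We shall construct classical solutions $g^{(0)}=\bar g,g^{(1)},g^{(2)},\dots$, each obtained from the previous one by adding waves of a much higher frequency to the initial metric. The waves carry the correction $\beta^k$ of Lemma \ref{wave}, so they leave almost no trace at later times. The correction lowers the mean logarithmic determinant of the initial metric, and this will drive the initial metrics to $g_0$.

We first describe the region in which the logarithms of their eigenvalues will stay. Let $\be=n^{-1/2}(1,\dots,1)$ and $\ell(x)=\sum_ix_i$. Let $\mathcal C\subset\R^n$ be the open circular cone of points
$$
x=\sigma(\be+\tau u),\qquad\sigma>0,\quad0\leqslant\tau<1,\quad u\perp\be,\quad|u|=\frac1{10\sqrt n}.
$$
On its closure we have
\begin{equation}\label{narrow}
0.9\,\sigma\leqslant\sqrt n\,x_i\leqslant1.1\,\sigma,\qquad|x|\geqslant\sigma,\qquad\ell(x)=\sqrt n\,\sigma.
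\end{equation}
Define
$$
\rho(x)=\frac\sigma{1-\tau^2},\qquad\mathcal T_R=\{x\in\mathcal C:\rho(x)<R\}.
$$
The function $\rho$ is smooth on $\mathcal C$ and homogeneous of degree one. The set $\mathcal T_R$ is open, is invariant under permutations of the coordinates, and lies in $(0,R)^n$. It has the shape of a drop with its tip at $0$.

\begin{lemma}\label{trap}
There is $R_0=R_0(n)$ with the following property. For $R\geqslant R_0$ and $\eta>0$ there is $a_*(\eta)\in(0,a_0]$, depending also on $R$ and $n$, such that every $x\in\mathcal T_R$ with $\ell(x)\geqslant\eta$ admits an index $k$ and a unit vector $p$ for which
\begin{equation}\label{trap1}
x+ap\cos\theta+\beta^k(ap)\in\mathcal T_R,\qquad\ell(\beta^k(ap))\leqslant-\frac{a^2}{50}
\end{equation}
for all $0\leqslant a\leqslant a_*(\eta)$ and all $\theta$.
\end{lemma}

\begin{proof}
We use only unit vectors $p$ such that either $p_k=0$ or $p\in\overline{\mathcal C}$. In the second case $p_k^2\leqslant1.21/3$ by \eqref{narrow}. So in both cases
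\begin{equation}\label{good}
1-2p_k^2\geqslant\tfrac16,\qquad p_k\,\ell(p)\geqslant0.
\end{equation}
By \eqref{drift}, $\ell(b^k(p))\leqslant-1/48$. This gives the second assertion of \eqref{trap1} for small $a$.

The set $\Sigma=\{x\in\mathcal C:\rho(x)\leqslant R,\ \ell(x)\geqslant\eta\}$ is compact. Hence, for small $a_*$, the first assertion holds whenever $\rho(x)\leqslant R/2$, with any pair $(k,p)$ as above. Assume now that $\rho(x)>R/2$. We write $\partial\rho$ and $\partial^2\rho$ for the Euclidean gradient and Hessian.

Choose $k$ so that $\partial_k\rho(x)$ is maximal. By homogeneity $\sum_ix_i\partial_i\rho=\rho>0$. So $\partial_k\rho>0$, and \eqref{narrow} gives $|\partial_i\rho|\leqslant2n\,\partial_k\rho$ for all $i$. Thus
\begin{equation}\label{normal}
\partial_k\rho(x)\geqslant\frac{|\partial\rho(x)|}{2n^{3/2}}.
\end{equation}
We claim that there is a unit vector $p$, with $p_k=0$ or $p\in\overline{\mathcal C}$, such that
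\begin{equation}\label{tangent}
\partial\rho(x)\cdot p=0,\qquad|\partial^2\rho(x)(p,p)|\leqslant C_n\frac{|\partial\rho(x)|}{\rho(x)}.
\end{equation}
By homogeneity it is enough to check this when $\rho(x)=1$, that is, when
$$
x=\gamma(\tau):=(1-\tau^2)(\be+\tau u).
$$

If $\tau\leqslant1/2$, take $p$ orthogonal to both $e_k$ and $\partial\rho(x)$. This is possible because $n\geqslant3$. These points $x$ form a compact subset of $\mathcal C$ on which $\partial\rho\neq0$, so \eqref{tangent} holds.

If $1/2<\tau<1$, take $p=-\dot\gamma/|\dot\gamma|$, where
$$
-\dot\gamma(\tau)=2\tau\be+(3\tau^2-1)u.
$$
Since $|3\tau^2-1|\leqslant2\tau$, we have $p\in\overline{\mathcal C}$. Differentiating $\rho(\gamma)=1$ twice gives $\partial\rho\cdot\dot\gamma=0$ and $\partial^2\rho(\dot\gamma,\dot\gamma)=-\partial\rho\cdot\ddot\gamma$. As $|\dot\gamma|\geqslant1$ and $|\ddot\gamma|\leqslant3$, \eqref{tangent} holds again.

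Taylor's formula, together with \eqref{drift} and \eqref{good}--\eqref{tangent}, now yields
\begin{align*}
\rho\big(x+ap\cos\theta+\beta^k(ap)\big)-\rho(x)
&=\frac{a^2}2\cos^2\theta\;\partial^2\rho(p,p)-\frac{a^2}8(1-2p_k^2)\,\partial_k\rho+O(a^3)\\
&\leqslant a^2|\partial\rho(x)|\Big(\frac{C_n}R-\frac1{96n^{3/2}}\Big)+O(a^3).
\end{align*}
On $\Sigma$ the remainder is uniform and $|\partial\rho|$ is bounded below. Take $R_0=192n^{3/2}C_n$. Then the right side is at most $0$ for $a\leqslant a_*(\eta)$, if $a_*(\eta)$ is small enough.
\end{proof}

Next we put the plane waves on the manifold. Let $g$ be a smooth solution of \eqref{RD} on $M\times[0,T]$, let $G=g(0)$, and let $0<a\leqslant a_0$. Suppose that we are given finitely many disjoint closed balls, and for each ball $B$ the following objects:
\begin{itemize}
\item an index $k$ and a unit vector $p\in\R^n$;
\item a smooth function $\chi$ with $0\leqslant\chi\leqslant1$, compactly supported in the interior of $B$;
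\item a smooth function $\varphi$ on $B$ such that $\nu:=|d\varphi|_G^2$ takes values in $[1/4,4]$;
\item a smooth $G$-orthonormal coframe $\omega_1,\dots,\omega_n$ on $B$ with $\omega_k=d\varphi/\sqrt\nu$.
\end{itemize}
On each ball define
\begin{equation}\label{H}
\begin{aligned}
H(y,s,\theta)&=\sum_i\Big(\exp X_i^k\big(\nu(y)s,\theta;a\chi(y)p\big)-1\Big)\,\omega_i(y)^2,\\
H^N(y,t)&=H\big(y,N^2t,N\varphi(y)\big),
\end{aligned}
\end{equation}
and put $H^N=0$ elsewhere. Then $G^N=G+H^N(\cdot,0)$ is a smooth metric. Let $\psi(s)=\min\{s^{1/4},s^{-1/4}\}$.

\begin{lemma}\label{add}
Suppose that $\Lambda^{-1}h\leqslant G\leqslant\Lambda h$. For all large $N$, the classical solution $g^N$ with initial value $G^N$ exists on $[0,T]$ and satisfies
\begin{equation}\label{add1}
\|g^N(t)-g(t)\|_\infty\leqslant C_0a\min\{1,(N^2t)^{-1/4}\},\qquad D_{g^N-g}(t)\leqslant C_0a\,\psi(N^2t),
\end{equation}
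where $C_0$ depends only on $n$ and $\Lambda$. Moreover, $g^N\to g$ in $C^\infty_{\rm loc}(M\times(0,T])$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Constants denoted by $C$ may depend on all the data except $N$. By Lemma \ref{wave}(1), $H$ and its derivatives of order at most $4$ are bounded by $Ce^{-s/10}$. Since $X^k$ vanishes at $p=0$, we also have $|\partial_\theta^iH|\leqslant C_0ae^{-s/10}$ for $i\leqslant2$. Hence, for large $N$ and after enlarging $C_0$,
\begin{equation}\label{Hest}
|\nabla^iH^N|\leqslant C_0aN^ie^{-N^2t/10}\qquad(i=0,1,2).
\end{equation}
Put $\tilde g=g+H^N$. For small $t$ it is close to the metric $G+H^N$, and for the remaining times $H^N\to0$ uniformly. So for large $N$ it is uniformly equivalent to $h$, with a constant independent of $N$.

Let $E$ and $\kappa$ be as in Lemma \ref{stab}. Since $g$ solves \eqref{shi}, $E$ vanishes outside the balls. Inside a ball,
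$$
E=N^2\Big[\partial_sH-|d\varphi|_{\tilde g}^2\,\partial_\theta^2H-Q_{\tilde g}(d\varphi\otimes\partial_\theta H)\Big]+O\big(Ne^{-N^2t/10}\big).
$$
The bracket vanishes if $\tilde g$ is replaced by $G+H$. To see this, fix $y$ and use the linear coordinates $z_i=\omega_i(y)$ on $T_yM$. In them the vanishing says that $X^k(\nu s,\sqrt\nu z_k;a\chi p)$ solves \eqref{cell}, which is true by parabolic scaling. The replacement changes $\tilde g$ by $g(t)-G=O(t)$. The same expansion may be differentiated once, so
\begin{equation}\label{Eest}
|E|+N^{-1}|\nabla E|+N^{-2}|\partial_tE|\leqslant CNe^{-N^2t/20}.
\end{equation}
In particular $\int_0^T\|E\|_\infty dt\leqslant C/N$. By \eqref{Hest}, $\int_0^T\kappa\,dt\leqslant C$.

Let $v=g^N-\tilde g$, so that $v(0)=0$, and let $r(t)=(t+N^{-2})^{1/2}$. Consider the maximal initial subinterval of $[0,T]$ on which $g^N$ exists and
\begin{equation}\label{boot}
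|v|\leqslant\delta,\qquad r|\nabla v|+r^2|\nabla^2v|\leqslant1.
\end{equation}
On this interval Lemma \ref{stab} gives $|v|\leqslant C/N$.

To estimate the derivatives, write \eqref{diff} as the linear system
$$
L_{g^N}v=\mathcal A\,\nabla v+\mathcal B\,v-E.
$$
Here $\mathcal A$ is linear in $(\nabla\tilde g,\nabla v)$, and $\mathcal B$ is linear in $(1,\nabla\tilde g\otimes\nabla\tilde g,\nabla^2\tilde g)$, with coefficients smooth in $(\tilde g,v)$. We have $|\nabla^i\partial_t^l\tilde g|\leqslant Cr^{-i-2l}$ for $i+l\leqslant3$. By \eqref{boot} and the equation, $|\partial_tv|\leqslant Cr^{-2}$. Interpolation then bounds the H\"older norm of $\nabla v$ in time.

Now rescale to unit size a backward parabolic cylinder at time $t$ whose radius is a small fixed multiple of $r(t)$. The coefficients of the rescaled system are bounded in a parabolic H\"older norm. By \eqref{Eest}, its source $r^2E$ is $O(1/N)$ in the same norm. We apply the Schauder estimates, using $v(0)=0$ if the cylinder meets $t=0$, and obtain
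\begin{equation}\label{vest}
|v|+r|\nabla v|+r^2|\nabla^2v|\leqslant C/N.
\end{equation}
For large $N$ this improves \eqref{boot}. Hence $g^N$ exists on $[0,T]$ and \eqref{vest} holds there.

By \eqref{vest}, $D_v(t)\leqslant CN^{-1}\min\{1,N\sqrt t\}$. Also $N^{-1}\leqslant T^{1/4}N^{-1/2}(N^2t)^{-1/4}$ for $t\leqslant T$. These facts and \eqref{Hest} give \eqref{add1} for large $N$, with a larger $C_0$.

Finally, on $[t_0,T]$ with $t_0>0$ the solutions $g^N$ are bounded in $C^2$ and converge uniformly to $g$. Interior estimates and interpolation make the convergence smooth for positive times.
\end{proof}

Now let $g_0$ be as in Theorem \ref{T2}, and fix $R\geqslant R_0$. For a metric $G$, let $x_G(y)\in\R^n$ list, in any order, the logarithms of the eigenvalues of $G(y)$ relative to $g_0(y)$. Call $G$ \emph{admissible} if it is smooth and $x_G(y)\in\mathcal T_R$ for every $y\in M$. Let $\mu$ be $\mu_h$ normalized to have mass one, and put
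$$
I(G)=\int_M\ell(x_G)\,d\mu=\int_M\log\det(g_0^{-1}G)\,d\mu.
$$
Since $\mathcal T_R\subset(0,R)^n$, every admissible metric satisfies
\begin{equation}\label{adm}
g_0\leqslant G\leqslant e^Rg_0,\qquad\|G-g_0\|_{L^1}\leqslant C\,I(G),
\end{equation}
with $C$ independent of $G$. In particular, one constant $C_0$ serves in Lemma \ref{add} for all admissible metrics.

\begin{lemma}\label{step}
Let $G$ be admissible, $\eta>0$ and $0<a\leqslant a_*(\eta)$. The balls and the objects in \eqref{H} can be chosen so that, for all large $N$, the metric $G^N$ is admissible and
\begin{equation}\label{step1}
I(G^N)\leqslant I(G)-c_1a^2\big(I(G)-2\eta\big),\qquad c_1=\frac1{100nR}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of continuity points of $g_0$ at which $\ell(x_G)\geqslant\eta$. Then
\begin{equation}\label{Omega}
I(G)\leqslant\eta+nR\,\mu(\Omega).
\end{equation}
Let $y_0\in\Omega$ and $x=x_G(y_0)$. Take $k$ and $p$ from Lemma \ref{trap}. Choose a $G$-orthonormal coframe at $y_0$ with $g_0(y_0)=\sum_ie^{-x_i}\omega_i^2$, and a smooth function $\varphi$ with $d\varphi(y_0)=\omega_k$. By the Gram--Schmidt process, the coframe extends near $y_0$ to a $G$-orthonormal one with $\omega_k=d\varphi/|d\varphi|_G$. Consider the metrics
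$$
\sum_i\exp X_i^k(0,\theta;a'p)\;\omega_i(y)^2,\qquad0\leqslant a'\leqslant a,\quad\theta\in\R/2\pi\mathbb Z.
$$
At $y=y_0$ their logarithmic eigenvalues relative to $g_0$ are $x+a'p\cos\theta+\beta^k(a'p)$. By \eqref{trap1} these form a compact subset of the open set $\mathcal T_R$. Since $g_0$ is continuous at $y_0$, the logarithmic eigenvalues stay in $\mathcal T_R$ on every sufficiently small ball centered at $y_0$. On such balls we also have $\nu\in[1/4,4]$.

By Vitali's covering theorem we can select finitely many disjoint balls $B$ of this kind, and cutoffs $\chi$ in them, with
$$
\sum_B\int_B\chi^2d\mu\geqslant\tfrac12\mu(\Omega).
$$
By the choice of the balls, $G^N$ is admissible for every $N$. By \eqref{H},
$$
I(G^N)-I(G)=\sum_B\int_B\Big[a\chi\,\ell(p)\cos(N\varphi)+\ell\big(\beta^k(a\chi p)\big)\Big]d\mu.
$$
The integral of the first term tends to $0$ as $N\to\infty$, because $d\varphi\neq0$. By \eqref{trap1}, the second term contributes at most $-a^2\mu(\Omega)/100$. With \eqref{Omega} we get
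$$
I(G^N)-I(G)\leqslant-c_1a^2(I(G)-\eta)+o(1),
$$
which implies \eqref{step1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The vectors $x_{g_1}(y)$ form a bounded set, and $x_{cg_1}=x_{g_1}+(\log c)(1,\dots,1)$. So for all large $c$ the vectors $x_{cg_1}(y)$ lie in a compact subset of $\mathcal C$. If $g_1=g_0$, this is true for all $c>1$. Fix such a $c$, and then fix $R\geqslant R_0$ so that $G_0=cg_1$ is admissible.

\emph{Step 1: The iteration.} Let
$$
a_j=a_1j^{-1/2}\qquad(j\geqslant1),
$$
where $a_1\leqslant\min\{1,a_*(1)\}$ is a small positive number, fixed in Step 2. Then
\begin{equation}\label{ell2}
\sum_ja_j^2=\infty,\qquad\sum_ja_j^q<\infty\quad\mbox{for all }2<q<\infty.
\end{equation}
Since $a_j\to0$, we can choose $\eta_j\to0$ with $a_j\leqslant a_*(\eta_j)$ for all $j$.

Put $g^{(0)}=\bar g$. Suppose that $g^{(j-1)}$ is a classical solution on $[0,T]$ with admissible initial value $G_{j-1}$. Apply Lemmas \ref{step} and \ref{add} with $a=a_j$, $\eta=\eta_j$ and a large frequency $N=N_j$. This gives a classical solution $g^{(j)}$ on $[0,T]$ with admissible initial value $G_j$. We take $N_j$ so large that \eqref{add1} and \eqref{step1} hold, that $N_j^{-2}<T$, that $N_j\geqslant4N_{j-1}$ if $j\geqslant2$, and that
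\begin{gather}
\|g^{(j)}-g^{(j-1)}\|_{C^{m+j}(M\times[\varepsilon/j,T])}\leqslant2^{-j}\varepsilon,\label{N1}\\
\|g^{(j-1)}(t)-G_{j-1}\|_\infty\leqslant a_j\qquad\mbox{for }0\leqslant t\leqslant N_j^{-2}.\label{N2}
\end{gather}
By \eqref{N1}, $g^{(j)}$ converges in $C^\infty_{\rm loc}(M\times(0,T])$ to a tensor $g$ that satisfies assertion (1).

\emph{Step 2: Uniform bounds.} Let $j\geqslant0$ and $t\geqslant N_{j+1}^{-2}$. For $i>j$ we have $(N_i^2t)^{-1/4}\leqslant2^{j+1-i}$. Summing the first estimate of \eqref{add1} gives
$$
\|g(t)-g^{(j)}(t)\|_\infty\leqslant2C_0a_{j+1}.
$$
In particular, $g$ is within $2C_0a_1$ of $\bar g$ for $t\geqslant N_1^{-2}$. For $j\geqslant1$, one more use of \eqref{add1}, together with \eqref{N2}, gives
\begin{equation}\label{track}
\|g(t)-G_{j-1}\|_\infty\leqslant(3C_0+1)a_j\qquad\mbox{for }N_{j+1}^{-2}\leqslant t\leqslant N_j^{-2}.
\end{equation}
The constant $C_0$ does not depend on $a_1$. So by \eqref{adm}, if $a_1$ is small enough, $g$ is uniformly equivalent to $h$ on $M\times(0,T]$. It is then a smooth solution of \eqref{RD}. Assertion (3) follows from \eqref{track} and $G_{j-1}\geqslant g_0$.

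\emph{Step 3: The initial value.} Fix $\eta>0$. For all $j$ with $\eta_j\leqslant\eta$, \eqref{step1} gives
$$
I(G_j)-2\eta\leqslant(1-c_1a_j^2)\big(I(G_{j-1})-2\eta\big).
$$
Since $\sum a_j^2=\infty$, we obtain $\limsup_jI(G_j)\leqslant2\eta$. Thus $I(G_j)\to0$. By \eqref{adm} and \eqref{track}, $g(t)\to g_0$ in $L^1$. So $g$ is a bounded solution with initial value $g_0$.

\emph{Step 4: The derivatives.} By the second estimate of \eqref{add1},
$$
D_g(t)\leqslant C\sqrt t+C_0\sum_ja_j\psi(N_j^2t).
$$
Lacunarity gives $\sum_j\psi(N_j^2t)\leqslant4$ for all $t$. Each term of this sum tends to $0$ as $t\to0$, and $a_j\to0$. So $D_g$ is bounded and $D_g(t)\to0$. For $2<q<\infty$, H\"older's inequality and \eqref{ell2} give
$$
\int_0^T\Big(\sum_ja_j\psi(N_j^2t)\Big)^q\frac{dt}t\leqslant4^{q-1}\sum_ja_j^q\int_0^\infty\psi(s)\frac{ds}s<\infty.
$$
Finally $K_g\leqslant C(t+D_g+D_g^2)$. This proves assertion (2).
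\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $\tilde g$ be the classical solution with initial value $g_0$, defined on $[0,T]$. For $c>1$, the classical solution with initial value $cg_0$ is $c\,\tilde g(t/c)$. It exists on $[0,T]$, and its volume at time $T$ tends to infinity with $c$. Theorem \ref{T2} with $g_1=g_0$ therefore gives bounded solutions with infinitely many different volumes at time $T$. Let $g$ be one of them, and define $\hat g$ by \eqref{Phi}.

We first show that $d_{g(t)}\to d_{g_0}$ uniformly. These functions are equi-Lipschitz on $M\times M$. Let $d$ be a uniform limit along a sequence $t\to0$. Assertion (3) gives $d\geqslant d_{g_0}$. For fixed $y$, the $g_0$-gradient of $d_{g(t)}(y,\cdot)$ is bounded almost everywhere by $1+C|g(t)-g_0|$, which tends to $1$ in $L^1$. So $d(y,\cdot)$ is $1$-Lipschitz for $g_0$, and $d\leqslant d_{g_0}$.

Since $|W|\leqslant Ct^{-1/2}$, the maps $\Phi_t$ converge uniformly to a continuous surjection $\Phi_0$, and $d_h(\Phi_t,\Phi_0)\leqslant C\sqrt t$. Choose $t_1>0$ such that $\Ric(\hat g)\geqslant-\hat g/(4t)$ for $t\leqslant t_1$. Then $\hat g(t)\geqslant(t/t_1)^{1/2}\hat g(t_1)$ for these $t$. For $y\neq y'$ it follows that
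$$
d_h(\Phi_0y,\Phi_0y')\geqslant C^{-1}t^{1/4}d_{\hat g(t_1)}(y,y')-C\sqrt t,
$$
which is positive for small $t$. So $\Phi_0$ is a homeomorphism. The two convergence statements now follow from
$$
d_{\hat g(t)}(y,y')=d_{g(t)}(\Phi_ty,\Phi_ty'),\qquad(\Phi_t)_*\mu_{\hat g(t)}=\mu_{g(t)},
$$
because $\mu_{g(t)}\to\mu_{g_0}$ in total variation.
\end{proof}

\begin{remark}
If $g_1=g_0$ and $1<c\leqslant2$, then $R$ can be chosen to depend only on $n$. By \eqref{adm} and \eqref{track}, uniqueness thus fails among solutions with $\frac12g_0\leqslant g(t)\leqslant\Lambda(n)g_0$ for small $t$. We have not determined the best constant $\Lambda(n)$.
\end{remark}

\begin{remark}
The assumption $n\geqslant3$ is used only in Lemma \ref{trap}. Corollary \ref{C} is obtained by creating volume, and on a closed surface the Gauss--Bonnet theorem forbids this. By Theorem \ref{T1}$(b)$, the scalar curvature of each non-classical solution that we construct from a smooth $g_0$ is unbounded below.
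\end{remark}

\begin{remark}
Two questions are left open. First, the tensor convergence $g(t)\to g_0$ is proved in DeTurck's gauge; for $\hat g$ itself we obtain only the convergence stated in Corollary \ref{C}. Second, Lemma \ref{step} uses the continuity of $g_0$ at almost every point. We do not know whether every $L^\infty$ metric is the initial value of a bounded solution.
\end{remark}

\end{document}
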